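\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ob}[thm]{Observation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\AB}[1]{\langle#1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
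\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}

\title{Invariance and Quantization of the Powers Index\\ of $E_0$--Semigroups on Type II$_1$ Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In 1988 Powers proposed an index theory for $E_0$--semigroups on $\cB(H)$ and on factors of type II$_1$. For $\cB(H)$, the index is an additive cocycle conjugacy invariant whose finite values are integers. For II$_1$ factors, Alevras defined the index as the Murray--von Neumann dimension of the normal part of Powers' boundary representation. Whether this number is a cocycle conjugacy invariant has remained open.

We prove that it is invariant even under stable cocycle conjugacy, so that it depends only on the Morita equivalence class of the product system, and that it is additive. We also determine its range, which is exactly
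\[
\{0\}\cup\bigl\{2\cos\tfrac\pi n\colon n=3,4,5,\ldots\bigr\}\cup[2,\infty].
\]
The restriction comes from a subfactor whose Jones index is the square of the Powers index. The discrete series is realized by shifting Brownian motions with Temperley--Lieb braid statistics. A refinement of the index with values in correspondences shows that the free flows of different ranks on $L(\mathbb F_\infty)$ are not cocycle conjugate.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{$E_0$--semigroup} on a von Neumann algebra $M$ is a $\sigma$--weakly continuous semigroup $\alpha=(\alpha_t)_{t\ge0}$ of normal unital endomorphisms with $\alpha_0=\id$. This paper is about the case where $M$ is a factor of type II$_1$.

\head{Historical introduction.}
Powers \cite{Pow88} began the study of $E_0$--semigroups on $\cB(H)$ and on II$_1$ factors at the same time. He measured the failure of $\alpha$ to be a group of automorphisms by a \emph{boundary representation}, and he proposed its multiplicity as an index. For $\cB(H)$, Arveson \cite{Arv89,Arv89a} obtained the index from the product system of $\alpha$. He showed that it is a cocycle conjugacy invariant and that it is additive under tensor products.

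For II$_1$ factors much less is known. Alevras \cite{Ale04} defined the index as the dimension over $M$ of the normal part of the boundary representation. This is a conjugacy invariant with values in $[0,\infty]$, and the Clifford flow of rank $k$ on the hyperfinite II$_1$ factor $\cR$ has index $k$. Margetts and Srinivasan \cite{MaSr13} proved that Clifford flows of different ranks are not cocycle conjugate. They did this by applying the boundary representation to an algebra built from the relative commutants $\alpha_t(M)'\cap M$. They did not settle the invariance of the index itself, and their invariants do not separate the free flows on $L(\mathbb F_\infty)$, whose relative commutants are trivial. To our knowledge both problems have stayed open, and no $E_0$--semigroup with a finite non-integer index has been exhibited.

\head{Motivation.}
Skeide \cite{Ske16} classified $E_0$--semigroups on arbitrary von Neumann algebras by product systems of correspondences. In particular, two $E_0$--semigroups are stably cocycle conjugate if and only if their product systems are Morita equivalent \cite[Sections 11 and 12]{Ske16}. To use this classification one needs computable invariants of product systems. The basic one, the index of \cite{Ske06}, is defined only for spatial product systems. On a II$_1$ factor a central unital unit would consist of isometries, hence of unitaries, implementing $\alpha$. So the product system of a proper $E_0$--semigroup on such a factor is never spatial. We show that Powers' index fills this gap, and that its arithmetic is that of subfactors.

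\head{Methodological introduction.}
A cocycle perturbation changes the generator of $\alpha$ and its domain, which are the data from which the boundary representation is defined. However, on a bounded time interval it changes the chain of subfactors $\alpha_s(M)$ only by a single inner automorphism. We recover the index from this chain, as the dimension of a module over the algebra of adapted processes. The idea goes back to the multiplicity of a filtration of Davis and Varaiya \cite{DaVa74}. For free Brownian motion it is close to the martingale representation theorem of Biane and Speicher \cite{BiSp98}.

The boundary space also carries a right action. If the index is finite, then uniqueness of the trace forces the right action to be normal, too. This produces a subfactor, and Jones' theorem \cite{Jon83} restricts the index.

For the values below $2$ we construct new flows. Their ingredients have several sources. Fock spaces twisted by a solution of the braid equation are due to Bo\.zejko and Speicher \cite{BoSp94}. Twists that depend on the positions of the particles are due to Liguori and Mintchev \cite{LiMi95}; see also \cite{BLW12}. Crossing symmetry as the condition for left and right fields to commute is from Correa da Silva and Lechner \cite{CoLe23}, with an operator-valued version in \cite{KuWi24}. Semicircular systems over an algebra and over a graph are from \cite{Shl99,GJS10}, and our braiding is Kauffman's \cite{Kau87}. What we add is that these ingredients combine to give a II$_1$ factor with an $E_0$--semigroup of index $2\cos\frac\pi n$. We prove all the properties of this construction that we use.

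\head{Results.}
The index $\ind\alpha$ and the \emph{boundary correspondence} $\partial\alpha$ are defined in Section \ref{bdSEC}.

\begin{thm}\label{A}
Let $\alpha$ and $\beta$ be $E_0$--semigroups on II$_1$ factors.
\begin{enumerate}
\item If $\alpha$ and $\beta$ are stably cocycle conjugate (in particular, if they are cocycle conjugate), then $\ind\alpha=\ind\beta$.
\item $\ind(\alpha\otimes\beta)=\ind\alpha+\ind\beta$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
The set of indices of $E_0$--semigroups on II$_1$ factors is
\[
\{0\}\cup\bigl\{2\cos\tfrac\pi n\colon n=3,4,5,\ldots\bigr\}\cup[2,\infty].
\]
The values $0$, $1$ and all values in $[2,\infty]$ occur on $\cR$. There is a II$_1$ factor on which all values occur.
\end{thm}

\begin{thm}\label{C}
The boundary correspondence is a cocycle conjugacy invariant. For the free flow of rank $k\in\{1,2,\ldots,\infty\}$ it is the $k$--fold multiple of the coarse correspondence. Free flows of different ranks are not cocycle conjugate.
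\end{thm}

Section \ref{invSEC} proves the invariance statements, Section \ref{finSEC} the restriction on the values, and Section \ref{tenSEC} additivity. Section \ref{exSEC} treats fermionic and free flows. Sections \ref{anySEC} and \ref{indSEC} construct the discrete series and complete the proof of Theorem \ref{B}. We do not know whether the values $2\cos\frac\pi n$ with $n\ge4$ occur on $\cR$.

\head{To the reader.}
II$_1$ factors have separable predual, and $\tau$ denotes the trace. Dimensions are normalized by $\dim_ML^2(M)=1$. Inner products are linear in the second argument. We write $\otimes$ for tensor products over $\C$ and $\odot$ for tensor products over an algebra.

A \emph{cocycle} for $\alpha$ is a strongly continuous family of unitaries in $M$ with $u_{s+t}=u_s\alpha_s(u_t)$. We call $\beta$ \emph{cocycle conjugate} to $\alpha$ if it is conjugate, by an isomorphism of algebras, to a semigroup $(\Ad u_t\circ\alpha_t)_{t\ge0}$. We call it \emph{stably cocycle conjugate} to $\alpha$ if this holds after tensoring both with the identity of $\cB(L)$, for some Hilbert space $L\ne\{0\}$.

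Let $\cC$ be a $\sigma$--weakly dense unital $C^*$--subalgebra of a von Neumann algebra $\cN$, and let $\rho$ be a unital representation of $\cC$ on $K$. A vector $\xi\in K$ is \emph{normal} if $\AB{\xi,\rho(\cdot)\xi}$ extends to a normal functional on $\cN$. If $z\in\cC^{**}$ is the central projection with $z\cC^{**}=\cN$, then the normal vectors form the subspace $\rho^{**}(z)K$, the \emph{normal part} of $\rho$. It is invariant under $\rho(\cC)$ and under $\rho(\cC)'$. On it $\rho$ extends to a normal representation of $\cN$, which we also denote by $\rho$. Taking normal parts commutes with direct sums and with amplification.

\section{The boundary representation}\label{bdSEC}

In this section we recall Powers' construction, in a form that shows how the boundary representation acts along the whole time axis.

Let $\alpha$ be an $E_0$--semigroup on a II$_1$ factor $M$, and put $H=L^2(M)$. Since $\tau\circ\alpha_t=\tau$, the maps $\alpha_t$ extend to a strongly continuous semigroup of isometries $U_t$ on $H$. They commute with the canonical conjugation $J$, and
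\[
U_tx=\alpha_t(x)U_t,\qquad xU_t^*=U_t^*\alpha_t(x)\qquad(x\in M).
\]
The projection $P_s=U_sU_s^*$ has range $L^2(\alpha_s(M))$. It therefore commutes with left and right multiplication by $\alpha_t(M)$ for all $t\ge s$.

By the Wold decomposition,
\[
H=H_u\oplus L^2(\R_+,B),
\]
where $U_t$ is unitary on $H_u$ and is the right shift on the second summand. The range of $1-P_t$ is $L^2([0,t),B)$. We write $s\mapsto\eta(s)$ for the second component of $\eta\in H$.

Let $G$ be the generator of $U$. For $\eta\in D(G^*)$ the function $\eta(\cdot)$ belongs to the Sobolev space $H^1$, and we use its continuous version. The map $\eta\mapsto\eta(0)$ sends $D(G^*)$ onto $B$, has kernel $D(G)$, and satisfies
\[
\AB{\eta(0),\eta'(0)}=-\AB{G^*\eta,\eta'}-\AB{\eta,G^*\eta'}.
\]
So $B$ is Powers' \emph{boundary space} $D(G^*)/D(G)$.

Let $\delta$ be the generator of $\alpha$. The norm closure of $D(\delta)$ is
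\[
\cA=\{x\in M\colon t\mapsto\alpha_t(x)\text{ is norm continuous}\}.
\]
This is an $\alpha$--invariant, $\sigma$--weakly dense unital $C^*$--subalgebra of $M$.

\begin{lem}\label{bdlem}
Every $x\in D(\delta)$ leaves $D(G)$ and $D(G^*)$ invariant. The formula $\pi(x)\eta(0)=(x\eta)(0)$ defines a unital representation of $D(\delta)$ on $B$, which extends to $\cA$. For $x\in\cA$, $\eta\in H$ and $t>0$,
\begin{equation}\label{fibre}
(\alpha_t(x)\eta)(s)=\pi(\alpha_{t-s}(x))\,\eta(s)\qquad\text{for almost all }s<t.
\end{equation}
\end{lem}

\begin{proof}
In a Hilbert space, a vector with bounded difference quotients belongs to the domain of the generator. So the first statement follows from $\|\alpha_h(x)-x\|\le h\|\delta(x)\|$ together with
\[
U_hx=xU_h+(\alpha_h(x)-x)U_h,\qquad U_h^*x=xU_h^*-U_h^*(\alpha_h(x)-x).
\]
Hence $\pi$ is a well-defined unital homomorphism from $D(\delta)$ into the linear maps on $B$.

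Let $x\in D(\delta)$ and $\eta,\eta'\in D(G^*)$. Evaluating $U_s^*\alpha_t(x)\eta=\alpha_{t-s}(x)U_s^*\eta$ at $0$ gives \eqref{fibre} for all $s\le t$. For $a<t$, the operator $\alpha_t(x)$ commutes with $P_a-P_t$. Therefore
\begin{align*}
\int_a^t\|(\alpha_t(x)\eta)(s)\|^2\,ds&\le\|x\|^2\int_a^t\|\eta(s)\|^2\,ds,\\
\int_a^t\AB{(\alpha_t(x)\eta)(s),\eta'(s)}\,ds&=\int_a^t\AB{\eta(s),(\alpha_t(x^*)\eta')(s)}\,ds.
\end{align*}
Divide by $t-a$ and let $a\uparrow t$. This gives $\|\pi(x)\|\le\|x\|$ and $\pi(x)^*=\pi(x^*)$. The rest follows by continuity.
\end{proof}

In the same way, right multiplication gives an antirepresentation $\pi'$ of $\cA$ on $B$. It commutes with $\pi$ and satisfies the right-handed version of \eqref{fibre}. The formula $j\eta(0)=(J\eta)(0)$ defines an antiunitary involution of $B$ with $j\pi(x)j=\pi'(x^*)$. Let $B^\ell$ and $B^r$ be the normal parts of $\pi$ and $\pi'$. Then $jB^\ell=B^r$.

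\begin{defi}
The \emph{Powers index} of $\alpha$ is $\ind\alpha=\dim_MB^\ell$, as in \cite{Ale04}. By symmetry, it is also the dimension of the right module $B^r$. The \emph{boundary correspondence} of $\alpha$ is the $M$--$M$--correspondence $\partial\alpha=B^\ell\cap B^r$.
\end{defi}

\begin{ob}\label{recob}
Let $\sigma$ be a normal unital representation of $M$ on a closed subspace $B_0$ of $B$. Suppose that, for all $x$ in a self-adjoint set of generators of $M$ and all $t>0$,
\begin{equation}\label{recog}
\alpha_t(x)\eta=\bigl(s\mapsto\sigma(\alpha_{t-s}(x))\eta(s)\bigr)\qquad\text{for all }\eta\in L^2([0,t),B_0).
\end{equation}
Both sides define normal representations of $M$, so \eqref{recog} holds for all $x\in M$. Comparing with \eqref{fibre} for $x\in\cA$ and letting $s\uparrow t$, we find $\pi(x)=\sigma(x)$ on $B_0$. Thus $B_0\subset B^\ell$.

In particular, \eqref{recog} holds for $B_0=B^\ell$, $\sigma=\pi$ and all $x\in M$, since it holds for $x\in\cA$. The same statements are true for right multiplication.
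\end{ob}

\section{Adapted processes and cocycle conjugacy}\label{invSEC}

We now describe $B^\ell$ in terms of the decreasing chain $M_s=\alpha_s(M)$, $0\le s\le1$, alone.

An \emph{adapted step process} is a function $a\colon[0,1)\to M$ for which there are times $0=t_0<\ldots<t_k=1$ such that $a$ has a constant value $a_i\in M_{t_i}$ on $[t_{i-1},t_i)$. These processes form a $*$--subalgebra of $L^\infty([0,1],M)$. Let $\cP_0$ be its norm closure and $\cP$ its $\sigma$--weak closure. Since $a_i$ commutes with $P_s$ for $s\le t_i$, the formula
\[
\rho(a)=\sum_ia_i(P_{t_{i-1}}-P_{t_i})
\]
defines a unital representation of $\cP_0$ on $(1-P_1)H=L^2([0,1),B)$. Right multiplication gives an antirepresentation $\rho'$ that commutes with $\rho$. Let $K^\ell$ and $K^r$ be the normal parts of $\rho$ and $\rho'$ with respect to $\cP$. All these objects depend only on the chain.

\begin{prop}\label{procprop}
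The formula $(\Phi y)(s)=\alpha_s(y(s))$ defines an isomorphism $\Phi$ from $L^\infty([0,1],M)$ onto $\cP$. We have $K^\ell=L^2([0,1),B^\ell)$, and $\Phi y$ acts on this space as multiplication by $s\mapsto\pi(y(s))$. The same holds for $K^r$, $B^r$ and $\pi'$.
\end{prop}

\begin{proof}
$\Phi$ is a trace preserving homomorphism of $L^\infty([0,1],M)$ into itself, so it is normal and injective. Its range contains the adapted step processes, because $\alpha_{t_i}(x)=\alpha_s(\alpha_{t_i-s}(x))$ for $s\le t_i$.

Let $x\in\cA$ and let $I\subset[0,1)$ be a half-open interval. Then $\Phi(1_I\otimes x)$ is the uniform limit, as the mesh tends to $0$, of the adapted step processes with values $\alpha_{t_i}(x)$ on $I$ and $0$ elsewhere. Since the elements $1_I\otimes x$ generate $L^\infty([0,1],M)$, the range of $\Phi$ is $\cP$. By \eqref{fibre}, the same approximation gives
\[
\rho(\Phi(1_I\otimes x))=1_I\otimes\pi(x).
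\]
A vector that is normal for $\rho$ is therefore normal for the representation $x\mapsto1\otimes\pi(x)$ of $\cA$. So $K^\ell\subset L^2([0,1),B^\ell)$.

Conversely, by Observation \ref{recob}, an adapted step process $a$ acts on $L^2([0,1),B^\ell)$ as multiplication by $s\mapsto\pi((\Phi^{-1}a)(s))$. This formula defines a normal representation of $\cP$.
\end{proof}

In particular, $\cP$ is a finite von Neumann algebra with center $L^\infty[0,1]$. The center-valued dimension of the $\cP$--module $K^\ell$ is a constant function:
\begin{equation}\label{cdim}
\dim_\cP K^\ell=\ind\alpha.
\end{equation}

\begin{lem}\label{cornerlem}
Let $\alpha$ and $\beta$ be $E_0$--semigroups on II$_1$ factors $M$ and $N$. Let $q\in\alpha_1(M)$ be a nonzero projection, and let $\theta\colon N\to qMq$ be an isomorphism with $\theta(\beta_s(N))=q\alpha_s(M)q$ for all $s\in[0,1]$. Then $\ind\beta=\ind\alpha$.
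\end{lem}

\begin{proof}
Regard $q$ as a constant process. Up to a scalar factor, $\theta$ identifies $L^2(N)$ with $qHq$. It identifies the projections $P_s$ of $\beta$, for $s\le1$, with the restrictions of those of $\alpha$. It identifies the process algebras of $\beta$ with $q\cP_0q$ and $q\cP q$, and it respects the centers $L^\infty[0,1]$.

For $\xi\in q(1-P_1)Hq$ we have $\AB{\xi,\rho(a)\xi}=\AB{\xi,\rho(qaq)\xi}$. So $\xi$ is normal for $q\cP_0q$ if and only if it is normal for $\cP_0$. The module $K^\ell$ of $\beta$ is therefore $qK^\ell q$.

The factor $\alpha_1(M)$ acts on $K^\ell$ from the right and commutes with $\cP$. The function $p\mapsto\dim_\cP(K^\ell p)$ on its projections is additive and is constant on equivalence classes. Hence $\dim_\cP(K^\ell q)=\tau(q)\dim_\cP K^\ell$, first for rational $\tau(q)$ and then, by monotonicity, in general. This includes the case of infinite dimension. As an element of $\cP$, the projection $q$ has center-valued trace $\tau(q)$. Thus
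\[
\dim_{q\cP q}(qK^\ell q)=\tau(q)^{-1}\dim_\cP(K^\ell q)=\dim_\cP K^\ell.
\]
Now apply \eqref{cdim} to $\beta$ and to $\alpha$.
\end{proof}

If $u$ is a cocycle and $\beta_t=\Ad u_t\circ\alpha_t$, then $u_1=u_s\alpha_s(u_{1-s})$ gives
\begin{equation}\label{chain}
u_1\alpha_s(x)u_1^*=\beta_s(u_{1-s}xu_{1-s}^*)\qquad(0\le s\le1).
\end{equation}
So the single automorphism $\Ad u_1$ maps the chain of $\alpha$ onto the chain of $\beta$.

\begin{proof}[Proof of Theorem \ref{A}(1)]
Let $\alpha$ act on $M$ and $\beta$ on $N$. By \eqref{chain}, a stable cocycle conjugacy yields an isomorphism $\theta\colon N\otimes\cB(L)\to M\otimes\cB(L)$ that maps $\beta_s(N)\otimes\cB(L)$ onto $\alpha_s(M)\otimes\cB(L)$ for all $s\le1$.

Let $e\in\cB(L)$ be a minimal projection. Then $q=\theta(1\otimes e)$ is a finite projection in the factor $\alpha_1(M)\otimes\cB(L)$. Conjugation by a unitary of this factor preserves the chain. So we may assume that $q\in\alpha_1(M)\otimes M_k(\C)$ for a finite-dimensional corner $M_k(\C)$ of $\cB(L)$. Lemma \ref{cornerlem} gives $\ind\beta=\ind(\alpha\otimes\id_{M_k(\C)})$. The same lemma, applied to $1\otimes e_{11}$, gives $\ind(\alpha\otimes\id_{M_k(\C)})=\ind\alpha$.
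\end{proof}

\begin{thm}\label{corrthm}
If $\beta_t=\Ad u_t\circ\alpha_t$ for a cocycle $u$, then $\partial\beta\cong\partial\alpha$ as $M$--$M$--correspondences.
\end{thm}

\begin{proof}
By \eqref{chain}, the unitary $\eta\mapsto u_1\eta u_1^*$ of $H$ intertwines the projections $P_s$ $(s\le1)$ and the left and right actions of the processes of $\alpha$ and $\beta$. By Proposition \ref{procprop} it restricts to a unitary
\[
L^2([0,1),\partial\alpha)\longrightarrow L^2([0,1),\partial\beta).
\]
This unitary commutes with $L^\infty[0,1]$, so it is a direct integral of unitaries $W_s\colon\partial\alpha\to\partial\beta$.

Put $x_s=u_{1-s}xu_{1-s}^*$. By \eqref{chain}, the process $s\mapsto\alpha_s(x)$ is carried to the process $s\mapsto\beta_s(x_s)$. Hence, for $x$ and $y$ in a countable generating $*$--closed subset of $M$ containing $1$, and for almost every $s$,
\[
W_s(x\xi y)=x_sW_s(\xi)y_s\qquad(\xi\in\partial\alpha).
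\]
Fix such an $s$. By normality the identity holds for all $x,y\in M$. Then $\xi\mapsto u_{1-s}^*W_s(\xi)u_{1-s}$ is an isomorphism of correspondences.
\end{proof}

\section{Finite index and subfactors}\label{finSEC}

The definition of the index uses only the left action. The next theorem shows that, for finite index, the right action is normal automatically.

\begin{thm}\label{finthm}
Suppose that $0<d=\ind\alpha<\infty$. Then $B^\ell=B^r=\partial\alpha$, and this correspondence has left and right dimension $d$. On it, $\pi'(M)\subset\pi(M)'$ is an inclusion of II$_1$ factors of Jones index $d^2$.
\end{thm}

\begin{proof}
The commutant $C$ of $\pi(M)$ on $B^\ell$ is a II$_1$ factor. Let $\tr$ be its normalized trace. The space $B^\ell$ is invariant under $\pi'(\cA)$, and the restrictions lie in $C$.

For $x\in M$, right multiplication by $\alpha_1(x)$ commutes with $\rho$. By Proposition \ref{procprop} it restricts to an element $\Theta(x)$ of $L^\infty([0,1],C)$, the commutant of $\cP$ on $K^\ell$. The map $(\id\otimes\tr)\circ\Theta\colon M\to L^\infty[0,1]$ is unital, positive and tracial. Since $M$ has only one tracial state, this map is $x\mapsto\tau(x)1$.

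For $x\in\cA$, the right-handed version of \eqref{fibre} says that $\Theta(x)(s)=\pi'(\alpha_{1-s}(x))$. So
\[
\tr\pi'(\alpha_{1-s}(x))=\tau(x)\qquad\text{for almost all }s.
\]
The left-hand side is continuous in $s$, so the identity also holds at $s=1$. Thus $\pi'\colon\cA\to C$ preserves the traces. It therefore extends to a normal antihomomorphism of $M$, which means that $B^\ell\subset B^r$. Applying $j$ gives the reverse inclusion, and it shows that the right dimension is also $d$.

Finally, $\dim_CB^\ell=1/d$. So $[C:\pi'(M)]=\dim_{\pi'(M)}B^\ell/\dim_CB^\ell=d^2$.
\end{proof}

Jones' theorem \cite{Jon83} states that the index of an inclusion of II$_1$ factors lies in the set $\{4\cos^2\frac\pi n\colon n\ge3\}\cup[4,\infty]$.

\begin{cor}\label{rangecor}
For every $E_0$--semigroup $\alpha$ on a II$_1$ factor,
\[
\ind\alpha\in\{0\}\cup\bigl\{2\cos\tfrac\pi n\colon n\ge3\bigr\}\cup[2,\infty].
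\]
\end{cor}

\begin{rem}
By Theorem \ref{corrthm}, the isomorphism class of the subfactor in Theorem \ref{finthm} is a cocycle conjugacy invariant. Hence so is its standard invariant.
\end{rem}

\section{Tensor products}\label{tenSEC}

\begin{proof}[Proof of Theorem \ref{A}(2)]
Let $\alpha$ act on $M$ and $\beta$ on $N$, and mark the objects belonging to $\beta$ with a tilde. The families $P$ and $\tilde P$ define spectral measures on $[0,\infty]$, in variables $s$ and $\tilde s$, with the unitary parts placed at $\infty$. They have no atoms in $[0,\infty)$. So the set $\{s=\tilde s<\infty\}$ is null for their product, and the non-unitary part of $U\otimes\tilde U$ is the sum of the spectral subspaces of $\{s<\tilde s\}$ and $\{\tilde s<s\}$.

The first of these consists of the functions $\eta\in L^2(\R_+,B\otimes\tilde H)$ with $\eta(s)\in B\otimes\tilde P_s\tilde H$. Writing $\eta(s)=(1\otimes\tilde U_s)F(s)$ identifies it with the space $L^2(\R_+,B\otimes\tilde H)$ of all functions $F$, and $U_t\otimes\tilde U_t$ becomes the shift. The second subspace is treated in the same way. So the boundary space of $\alpha\otimes\beta$ is
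\[
(B\otimes\tilde H)\oplus(H\otimes\tilde B).
\]
Let $x\in\cA$ and $y\in\tilde\cA$. By \eqref{fibre}, the operator $\alpha_t(x)\otimes\beta_t(y)$ acts on $F(s)$, for $s<t$, as $\pi(\alpha_{t-s}(x))\otimes\beta_{t-s}(y)$, and similarly on the second summand. The boundary representation therefore sends $x\otimes y$ to $(\pi(x)\otimes y)\oplus(x\otimes\tilde\pi(y))$.

A normal vector is normal for the restrictions to $\cA\otimes1$ and to $1\otimes\tilde\cA$. So it lies in $(B^\ell\otimes\tilde H)\oplus(H\otimes\tilde B^\ell)$. By Observation \ref{recob}, all vectors in this subspace are normal. Its dimension over $M\otimes N$ is $\ind\alpha+\ind\beta$.
\end{proof}

\section{Fermionic flows and free flows}\label{exSEC}

Put $\Delta_k=\{(t_1,\ldots,t_k)\in\R_+^k\colon t_1<\ldots<t_k\}$, and let $S_t$ denote the right shift on $L^2(\R_+)$ and on its multiples.

Let $E$ be a separable Hilbert space and let $\cF$ be the antisymmetric Fock space over $L^2(\R_+,E)$, with vacuum $\Omega$. We identify $\cF$ with $\bigoplus_kL^2(\Delta_k,E^{\otimes k})$. Splitting off the earliest particle,
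\begin{equation}\label{first}
F(s)(t_1,\ldots,t_k)=\psi(s,s+t_1,\ldots,s+t_k),
\end{equation}
identifies $\cF\ominus\C\Omega$ with $L^2(\R_+,E\otimes\cF)$. It turns the second quantization of $S_t$ into the shift. We also have the factorization $\cF=\cF_{[0,t)}\otimes\cF_{[t,\infty)}$.

In the next two examples the algebra is generated by sums of creation and annihilation operators. If $b$ is localized in $[0,t)$ and $b'$ in $[t,\infty)$, then $bb'\Omega=b\Omega\otimes b'\Omega$. So right multiplication by $\alpha_t(x)$ acts only on the factor $\cF_{[t,\infty)}$. Consequently it acts on $F(s)$, for $s<t$, as $1_E$ tensored with right multiplication by $\alpha_{t-s}(x)$. This is the hypothesis of Observation \ref{recob} for the right action.

\begin{ex}\label{cliffex}
The \emph{Clifford flow} of rank $k\in\{1,2,\ldots,\infty\}$ is the shift on the II$_1$ factor $M\cong\cR$ generated by the Clifford algebra of $L^2(\R_+,\R^k)$. Here $L^2(M)=\cF$ with $E=\C^k$. So $B=B^r=\C^k\otimes L^2(M)$ as a right module, and the index is $k$, in agreement with \cite{Ale04}.
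\end{ex}

\begin{ex}\label{carex}
Let $0<\mu\le\frac12$ and $\lambda=\mu/(1-\mu)$. Let $N$ be generated by the CAR algebra over $L^2(\R_+)$ in the gauge invariant quasi-free state $\omega$ with $\omega(a^*(f)a(f))=\mu\|f\|^2$. In the Araki--Wyss representation \cite{ArWy64}, $L^2(N,\omega)=\cF$ with $E=\C e_+\oplus\C e_-$. The gauge action is implemented by the charge, which is the number of particles of type $+$ minus the number of type $-$.

Let $N_i$ and $\cF^{(i)}=\overline{N_i\Omega}$ be the subspaces of charge $i$. The KMS condition reads
\[
\omega(bb^*)=\lambda^i\omega(b^*b)\qquad(b\in N_i).
\]
In particular, $\omega$ is a trace on $M=N_0$, and $M$ acts normally on $\cF$ from the right.

By the Jordan--Wigner transformation, $(N,\omega)$ is an infinite tensor power of $M_2(\C)$ with a diagonal state, and the gauge action is a product action. Finite permutations of the tensor factors are implemented by unitaries in $M$, and only scalars are invariant under all of them. So $M$ is a factor. It is generated by an increasing sequence of finite-dimensional algebras, and hence $M\cong\cR$.

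Let $\alpha$ be the restriction of the shift to $M$. We have $L^2(M)=\cF^{(0)}$, so \eqref{first} and Observation \ref{recob} give
\[
B=B^r=(e_+\otimes\cF^{(-1)})\oplus(e_-\otimes\cF^{(1)}).
\]
For $i=\pm1$, choose a maximal family of nonzero partial isometries $b_\nu\in N_i$ with orthogonal ranges. The set $N_iN_i^*$ spans a nonzero ideal of the factor $M$, so $pN_i\ne\{0\}$ for every nonzero projection $p\in M$. By polar decomposition and maximality, $\sum_\nu b_\nu b_\nu^*=1$. Thus $\cF^{(i)}=\bigoplus_\nu b_\nu L^2(M)$ has right dimension $\sum_\nu\omega(b_\nu^*b_\nu)=\lambda^{-i}$. We obtain
\[
\ind\alpha=\lambda+\lambda^{-1},
\]
and these numbers fill the interval $[2,\infty)$.
\end{ex}

We turn to the \emph{free flow} of rank $k$. Now let $\cF=\bigoplus_iL^2(\R_+^i,(\C^k)^{\otimes i})$ be the full Fock space, with left creation operators $\ell(f)$. The factor $M\cong L(\mathbb F_\infty)$ is generated by the operators $\ell(f)+\ell(f)^*$ with $f\in L^2(\R_+,\R^k)$, and $\alpha_t$ replaces $f$ by $S_tf$. We have $L^2(M)=\cF$, and right multiplication by a generator is the corresponding sum of right creation and annihilation operators.

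\begin{proof}[Proof of Theorem \ref{C}]
The first statement is Theorem \ref{corrthm}.

Almost every point of $\R_+^i$ has a unique smallest coordinate $s$. Separate the coordinates to its left from those to its right, and subtract $s$ from all of them. This identifies $\cF\ominus\C\Omega$ with $L^2(\R_+,\cF\otimes\C^k\otimes\cF)$, and $U_t$ becomes the shift.

Suppose that $f$ vanishes on $[0,t)$ and that $s<t$. Then $\ell(f)$ and $\ell(f)^*$ neither create nor remove a coordinate smaller than $t$. They therefore act on the fibre over $s$ as $\ell(S_s^*f)\otimes1\otimes1$ and its adjoint. The right-handed operators act on the third factor in the same way. By Observation \ref{recob},
\[
\partial\alpha=L^2(M)\otimes\C^k\otimes L^2(M)
\]
with the outer actions. This is a normal module over $M\otimes M^{\rm op}$ of dimension $k$. The dimension does not change if both actions are composed with the same automorphism of $M$. So $k$ is a cocycle conjugacy invariant.
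\end{proof}

\section{Anyonic flows: The construction}\label{anySEC}

In this section and the next we fix $n\ge4$ and put $d=2\cos\frac\pi n$.

\head{The braiding.}
Let $Q=\C^{n-1}$, with minimal projections $p_1,\ldots,p_{n-1}$. Let $\tau$ be the state on $Q$ for which $\mu_v=\tau(p_v)$ is proportional to $\sin\frac{\pi v}n$. Write $v\sim w$ if $|v-w|=1$. Then
\begin{equation}\label{PF}
\sum_{w\sim v}\mu_w=d\mu_v.
\end{equation}
Let $X$ be the Hilbert space with orthonormal basis $\{(v,w)\colon v\sim w\}$. It is a $Q$--bimodule with $p_v(v,w)p_w=(v,w)$, and $(v,w)^*=(w,v)$ extends to an antiunitary involution with $(q\xi q')^*=q'^*\xi^*q^*$. Define $\AB{\xi,\eta}_Q\in Q$ by $\tau(\AB{\xi,\eta}_Q\,q)=\AB{\xi,\eta q}$. Let $X^k$ be the $k$th tensor power of $X$ over $Q$, with $X^0=L^2(Q)$. It is a finite-dimensional Hilbert space, the scalar product being $\tau$ of the $Q$--valued one.

Define a bimodule map $m\colon X^2\to X^0$ by $m(\xi\odot\eta)=\AB{\xi^*,\eta}_Q$. A subscript $i$ on a map defined on $X^2$ means that it acts on the factors $i$ and $i+1$ of a tensor power. The definition of the scalar products shows that the maps
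\begin{equation}\label{adj}
y\mapsto\xi\odot y,\quad y\mapsto y\odot\xi\qquad\text{have adjoints}\qquad y\mapsto m_1(\xi^*\odot y),\quad y\mapsto m_k(y\odot\xi^*),
\end{equation}
where the adjoints are defined on $X^k$.

The vectors $b=\sqrt{\mu_w}\,(v,w)$ satisfy $\sum_bb\AB{b,\xi}_Q=\xi$ for all $\xi\in X$. Hence $m^*(1)=\sum_bb\odot b^*$, which gives $m_2m_1^*=1$ on $X$. Taking adjoints, $m_1m_2^*=1$. By \eqref{PF},
\[
mm^*=\sum_b\AB{b^*,b^*}_Q=\sum_v\sum_{w\sim v}\frac{\mu_w}{\mu_v}\,p_v=d.
\]
So $e=m^*m$ satisfies the Temperley--Lieb relations $e^2=de$, $e_1e_2e_1=e_1$ and $e_2e_1e_2=e_2$. Put
\[
\zeta=ie^{i\pi/2n},\qquad R=\zeta+\zeta^{-1}e.
\]

\begin{lem}\label{Rlem}
$R$ is a unitary bimodule map on $X^2$, and:
\begin{enumerate}
\item $R_1R_2R_1=R_2R_1R_2$.
\item $m_1R_2^{\varepsilon}=m_2R_1^{-\varepsilon}$ on $X^3$, for $\varepsilon=\pm1$.
\item $1$ is not an eigenvalue of $R^2$.
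\end{enumerate}
\end{lem}

\begin{proof}
We have $\zeta^2+\zeta^{-2}=-d$, so $R^*=\zeta^{-1}+\zeta e$ is the inverse of $R$. Expanding with the Temperley--Lieb relations gives
\[
R_1R_2R_1-R_2R_1R_2=(\zeta+d\zeta^{-1}+\zeta^{-3})(e_1-e_2)=0.
\]
Both sides of (2) equal $\zeta^{\varepsilon}m_1+\zeta^{-\varepsilon}m_2$. The eigenvalues of $R$ are among $\zeta$ and $\zeta+d\zeta^{-1}=-\zeta^{-3}$. Their squares are $-e^{i\pi/n}$ and $-e^{-3i\pi/n}$, and neither is $1$ when $n\ge4$.
\end{proof}

\head{The Fock space.}
On $L^2(\R_+^k,X^k)$ define unitary involutions
\[
(T_i\psi)(t_1,\ldots,t_k)=R_i^{\,\sgn(t_i-t_{i+1})}\psi(\ldots,t_{i+1},t_i,\ldots)\qquad(1\le i<k).
\]
The relation $T_1T_2T_1=T_2T_1T_2$ amounts to $R_1^aR_2^bR_1^c=R_2^cR_1^bR_2^a$, where $a,b,c$ are the signs of $t_1-t_2$, $t_1-t_3$ and $t_2-t_3$. If $a=c$, then $b=a$. So we always have $b\in\{a,c\}$, and in these cases the identity follows from Lemma \ref{Rlem}(1). The $T_i$ therefore generate a unitary representation of the symmetric group.

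Let $\Sym$ be the projection onto its fixed vectors, and let $\cF_k$ be the range of $\Sym$. Put
\[
\cF=\bigoplus_{k\ge0}\cF_k,\qquad\Omega=1\in\cF_0=L^2(Q).
\]
The algebra $Q$ acts on $\cF$ from both sides.

For $h=f\otimes\xi$ with $f\in L^2(\R_+)$ and $\xi\in X$, put $h^*=\bar f\otimes\xi^*$. For $\psi\in\cF_k$ define
\begin{align*}
\ell^+(h)\psi&=\sqrt{k+1}\,\Sym(h\odot\psi)=\tfrac1{\sqrt{k+1}}\sum_{i=0}^kT_i\cdots T_1(h\odot\psi),\\
r^+(h)\psi&=\sqrt{k+1}\,\Sym(\psi\odot h)=\tfrac1{\sqrt{k+1}}\sum_{i=0}^kT_{i+1}\cdots T_k(\psi\odot h),\\
\ell^-(h)\psi&=\sqrt k\int f(t)\,m_1\bigl(\xi\odot\psi(t,\cdot)\bigr)\,dt,\\
r^-(h)\psi&=\sqrt k\int f(t)\,m_k\bigl(\psi(\cdot,t)\odot\xi\bigr)\,dt.
\end{align*}
Empty products are $1$, and $\ell^-$ and $r^-$ vanish on $\cF_0$. By \eqref{adj}, $\ell^-(h^*)$ and $r^-(h^*)$ are adjoint to $\ell^+(h)$ and $r^+(h)$. On $\cF_k$, all four operators have norm at most $C_h\sqrt{k+1}$. The \emph{left} and \emph{right fields} are
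\[
\varphi(h)=\ell^+(h)+\ell^-(h),\qquad\varphi'(h)=r^+(h)+r^-(h),
\]
defined on the algebraic direct sum $\cF_{\rm fin}$ of the spaces $\cF_k$. The left fields commute with the right action of $Q$, and the right fields commute with the left action.

\begin{lem}\label{commlem}
$\varphi(h)$ and $\varphi'(g)$ commute on $\cF_{\rm fin}$.
\end{lem}

\begin{proof}
Let $h=f\otimes\xi$, $g=f'\otimes\eta$ and $\psi\in\cF_k$. Both $\ell^+(h)r^+(g)\psi$ and $r^+(g)\ell^+(h)\psi$ are the same multiple of $\Sym(h\odot\psi\odot g)$. So the creation operators commute, and so do their adjoints. It remains to show that
\[
[\ell^-(h),r^+(g)]=[r^-(g),\ell^+(h)].
\]
In the sum defining $r^+(g)\psi$, the terms with $i\ge1$ do not act on the first factor. Under $\ell^-(h)$ they add up to $r^+(g)\ell^-(h)\psi$. So the first commutator is the contribution of the term $i=0$. With $\varepsilon_i=\sgn(t-t_i)$, its value at $(t_1,\ldots,t_k)$ is
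\[
\int f(t)f'(t)\;m_1R_2^{\varepsilon_1}R_3^{\varepsilon_2}\cdots R_{k+1}^{\varepsilon_k}\bigl(\xi\odot\psi(t_1,\ldots,t_k)\odot\eta\bigr)\,dt.
\]
In the same way, the second commutator comes from the term $i=k$ of $\ell^+(h)\psi$. Its value is
\[
\int f(t)f'(t)\;m_{k+1}R_k^{-\varepsilon_k}\cdots R_1^{-\varepsilon_1}\bigl(\xi\odot\psi(t_1,\ldots,t_k)\odot\eta\bigr)\,dt.
\]
By Lemma \ref{Rlem}(2), and because $R_1$ commutes with $R_3,\ldots,R_{k+1}$,
\[
m_1R_2^{\varepsilon_1}R_3^{\varepsilon_2}\cdots R_{k+1}^{\varepsilon_k}=m_2R_3^{\varepsilon_2}\cdots R_{k+1}^{\varepsilon_k}R_1^{-\varepsilon_1}.
\]
After $k$ such steps the first integrand becomes the second.
\end{proof}

\head{The algebra and the semigroup.}
Call $h=f\otimes\xi$ \emph{real} if $f$ is real and $\xi=\xi^*$. Every elementary tensor is a linear combination of real ones.

A product of $N$ fields from a fixed finite set has norm at most $C^N\sqrt{(k+N)!/k!}$ on $\cF_k$. By Nelson's theorem on analytic vectors, $\varphi(h)$ and $\varphi'(h)$ are therefore essentially self-adjoint for real $h$. The same estimate shows that the double power series for $e^{i\varphi(h)}e^{i\varphi'(g)}$ converges absolutely on $\cF_{\rm fin}$. By Lemma \ref{commlem}, these two unitaries commute.

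Let $M$ be the von Neumann algebra generated by the left action of $Q$ and the unitaries $e^{i\varphi(h)}$ with $h$ real. Define $M^r$ in the same way, using the right action and $\varphi'$. Then $M^r\subset M'$.

\begin{prop}\label{traceprop}
$\AB{\Omega,\cdot\,\Omega}$ is a faithful normal trace on $M$, and $L^2(M)=\cF$. Right multiplication by $q\in Q$ is the given right action, and right multiplication by $e^{i\varphi(h)}$ is $e^{i\varphi'(h)}$. There is an $E_0$--semigroup $\alpha$ on $M$ with
\[
\alpha_t(q)=q,\qquad\alpha_t\bigl(e^{i\varphi(h)}\bigr)=e^{i\varphi(S_th)}.
\]
Its isometries $U_t$ translate all time variables by $t$.
\end{prop}

\begin{proof}
The subspace $\overline{M\Omega}$ contains $\cF_0$ and reduces the self-adjoint fields. So it contains all vectors $\varphi(h_1)\cdots\varphi(h_k)\Omega$. The top component of such a vector is a nonzero multiple of $\Sym(h_1\odot\cdots\odot h_k)$. By induction on $k$, the vector $\Omega$ is cyclic for $M$. Likewise it is cyclic for $M^r$, and hence it is separating for $M$.

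We have $\varphi(h)\Omega=h=\varphi'(h)\Omega$. Lemma \ref{commlem} gives $\varphi(h)^N\Omega=\varphi'(h)^N\Omega$ for all $N$. Thus, for each generator $u$ of $M$, the corresponding generator $u'$ of $M^r$ satisfies $u\Omega=u'\Omega$ and $u^*\Omega=u'^*\Omega$. For $x\in M$ it follows that $xu\Omega=u'x\Omega$ and that
\[
\AB{\Omega,xu\Omega}=\AB{u'^*\Omega,x\Omega}=\AB{\Omega,ux\Omega}.
\]
So the state is a trace, and $u'$ is right multiplication by $u$.

The operators $T_i$ depend only on the order of the times. So translation defines a strongly continuous semigroup of isometries $U_t$ on $\cF$. It fixes $\Omega$, commutes with $Q$, and satisfies $U_t\varphi(h)=\varphi(S_th)U_t$. Hence shifting the generators does not change the trace of any word in them. The shift therefore extends to a normal unital endomorphism $\alpha_t$ of $M$, and $\alpha_t(x)\Omega=U_tx\Omega$. This formula gives the semigroup law and continuity.
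\end{proof}

\section{Anyonic flows: Factoriality and index}\label{indSEC}

Restriction to $\Delta_k$, multiplied by $\sqrt{k!}$, identifies $\cF_k$ with $L^2(\Delta_k,X^k)$. We use this picture from now on. For $\mathbf t=(t_0,\ldots,t_k)\in\Delta_{k+1}$, let $\mathbf t^i$ be $\mathbf t$ with $t_i$ omitted. For $h=f\otimes\xi$ and $\psi\in\cF_k$, the creation operators become
\begin{equation}\label{ordered}
\begin{aligned}
(\ell^+(h)\psi)(\mathbf t)&=\sum_{i=0}^kf(t_i)\,R_i^{-1}\cdots R_1^{-1}\bigl(\xi\odot\psi(\mathbf t^i)\bigr),\\
(r^+(h)\psi)(\mathbf t)&=\sum_{i=0}^kf(t_i)\,R_{i+1}^{-1}\cdots R_k^{-1}\bigl(\psi(\mathbf t^i)\odot\xi\bigr).
\end{aligned}
\end{equation}

\begin{prop}\label{factorprop}
$M$ is a II$_1$ factor.
\end{prop}

\begin{proof}
$M$ is finite and infinite-dimensional, and it acts on a separable Hilbert space. Let $z\in M$ be central, and let $z_k\in\cF_k$ be the components of $z\Omega$.

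For real $h$ and $\theta\in\R$, we have $e^{i\theta\varphi(h)}z\Omega=e^{i\theta\varphi'(h)}z\Omega$. Pair this identity with a vector in $\cF_{k+1}$ and differentiate at $\theta=0$. This gives
\begin{equation}\label{central}
\bigl(\ell^+(h)-r^+(h)\bigr)z_k=\bigl(r^-(h)-\ell^-(h)\bigr)z_{k+2}\qquad(k\ge0).
\end{equation}
By linearity, \eqref{central} holds for all $h=f\otimes\xi$.

Fix $\xi\in X$ and $L>0$. Take $f(t)=e^{i\nu t}1_{[0,L]}(t)$ and let $\nu\to\infty$. These functions tend to $0$ weakly. The right-hand side of \eqref{central} is the image of $f$ under a Hilbert--Schmidt operator, so it tends to $0$ in norm. By \eqref{ordered}, the left-hand side is
\[
\sum_{i=0}^ke^{\mathrm i\nu t_i}\,1_{[0,L]}(t_i)\,D_i\bigl(z_k(\mathbf t^i)\bigr),
\]
where $\mathrm i$ is the imaginary unit and
\[
D_i(y)=R_i^{-1}\cdots R_1^{-1}(\xi\odot y)-R_{i+1}^{-1}\cdots R_k^{-1}(y\odot\xi).
\]
Each summand is square integrable. By the Riemann--Lebesgue lemma, the scalar product of two different summands tends to $0$. Their norms do not depend on $\nu$, so every summand vanishes.

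Now $L$ is arbitrary, and for almost every point of $\Delta_k$ each of the $k+1$ gaps in which a further time can be inserted has positive length. Hence almost every value $y$ of $z_k$ satisfies $D_i(y)=0$ for all $i=0,\ldots,k$. Since $X$ is finite-dimensional, this holds for all $\xi\in X$ simultaneously.

Let $k\ge1$ and put $w=R_{k-1}^{-1}\cdots R_1^{-1}(\xi\odot y)$. The equations for $i=k$ and $i=k-1$ read
\[
R_k^{-1}w=y\odot\xi,\qquad w=R_k^{-1}(y\odot\xi).
\]
So $R_k^2(y\odot\xi)=y\odot\xi$. By Lemma \ref{Rlem}(3), $y\odot\xi=0$ for all $\xi$. Every vertex has a neighbour, so $y=0$.

Thus $z\Omega=z_0\in Q$. The equation for $k=0$ says that $\xi z_0=z_0\xi$ for all $\xi\in X$. So $z_0$ takes the same value at neighbouring vertices, and $z$ is a scalar.
\end{proof}

\begin{thm}\label{anythm}
The $E_0$--semigroup $\alpha$ of Proposition \ref{traceprop} has index $2\cos\frac\pi n$.
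\end{thm}

\begin{proof}
$U_t$ is the identity on $\cF_0$. Formula \eqref{first} identifies $\cF\ominus\cF_0$ with $L^2(\R_+,X\odot\cF)$, and $U_t$ becomes the shift. So $B=X\odot L^2(M)$. This is a normal right $M$--module, with $M$ acting on the second factor. We check that this action is $\pi'$.

Let $h=f\otimes\xi$, where $f$ vanishes on $[0,t)$. Consider the second formula in \eqref{ordered} at a point with $t_0=s<t$. The term $i=0$ is absent, and the other terms leave the first tensor factor untouched. So $r^+(h)$ acts on the fibre $F(s)$ as $1\odot r^+(S_s^*h)$. The operator $r^+(h)$ commutes with $P_t$, because it creates no time smaller than $t$. Taking adjoints, $r^-(h)$ acts on $F(s)$ as $1\odot r^-(S_s^*h)$.

For real $h$, summing the exponential series on $\cF_{\rm fin}$ shows that $e^{i\varphi'(h)}$ acts on $F(s)$ as $1\odot e^{i\varphi'(S_s^*h)}$. The right action of $Q$ also affects only the second factor. By Proposition \ref{traceprop}, the right-handed version of \eqref{recog} holds for all generators of $M$. Observation \ref{recob} gives $B^r=B$, with the stated action.

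As a right module,
\[
X\odot L^2(M)\cong\bigoplus_v\bigoplus_{w\sim v}p_wL^2(M).
\]
By \eqref{PF}, its dimension is $\sum_v\sum_{w\sim v}\mu_w=d\sum_v\mu_v=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Corollary \ref{rangecor}, no other values are possible. The identity semigroup on $\cR$ has index $0$. Example \ref{cliffex} gives $1=2\cos\frac\pi3$ and $\infty$ on $\cR$, and Example \ref{carex} gives all of $[2,\infty)$ on $\cR$. Theorem \ref{anythm} gives $2\cos\frac\pi n$ for each $n\ge4$, on a II$_1$ factor $M^{(n)}$.

Let $N$ be the infinite tensor product, with respect to the traces, of $\cR$ and countably infinitely many copies of each $M^{(n)}$. Then $\cR\otimes N\cong N\cong M^{(n)}\otimes N$. By Theorem \ref{A}(2), $\ind(\alpha\otimes\id_N)=\ind\alpha$. So all values occur on $N$.
\end{proof}

\begin{rem}
We have not decided whether the factors $M^{(n)}$ are hyperfinite. If they are, then every value of the Powers index occurs on $\cR$.
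\end{rem}

\begin{thebibliography}{MaSr13}

\bibitem[Ale04]{Ale04} A.~Alevras, \emph{One parameter semigroups of endomorphisms of factors of type II$_1$}, J. Operator Theory \textbf{51} (2004), 161--179.

\bibitem[ArWy64]{ArWy64} H.~Araki and W.~Wyss, \emph{Representations of canonical anticommutation relations}, Helv. Phys. Acta \textbf{37} (1964), 136--159.

\bibitem[Arv89]{Arv89} W.~Arveson, \emph{Continuous analogues of Fock space}, Mem. Amer. Math. Soc. \textbf{80} (1989), no.~409.

\bibitem[Arv89a]{Arv89a} W.~Arveson, \emph{An addition formula for the index of semigroups of endomorphisms of $\cB(H)$}, Pacific J. Math. \textbf{137} (1989), 19--36.

\bibitem[BiSp98]{BiSp98} P.~Biane and R.~Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields \textbf{112} (1998), 373--409.

\bibitem[BLW12]{BLW12} M.~Bo\.zejko, E.~Lytvynov, and J.~Wysocza\'nski, \emph{Noncommutative L\'evy processes for generalized (particularly anyon) statistics}, Comm. Math. Phys. \textbf{313} (2012), 535--569.

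\bibitem[BoSp94]{BoSp94} M.~Bo\.zejko and R.~Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. \textbf{300} (1994), 97--120.

\bibitem[CoLe23]{CoLe23} R.~Correa da Silva and G.~Lechner, \emph{Modular structure and inclusions of twisted Araki--Woods algebras}, Comm. Math. Phys. \textbf{402} (2023), 2339--2386.

\bibitem[DaVa74]{DaVa74} M.~H.~A. Davis and P.~Varaiya, \emph{The multiplicity of an increasing family of $\sigma$--fields}, Ann. Probab. \textbf{2} (1974), 958--963.

\bibitem[GJS10]{GJS10} A.~Guionnet, V.~F.~R. Jones, and D.~Shlyakhtenko, \emph{Random matrices, free probability, planar algebras and subfactors}, Quanta of Maths, Clay Math. Proc. \textbf{11}, Amer. Math. Soc., 2010, 201--239.

\bibitem[Jon83]{Jon83} V.~F.~R. Jones, \emph{Index for subfactors}, Invent. Math. \textbf{72} (1983), 1--25.

\bibitem[Kau87]{Kau87} L.~H. Kauffman, \emph{State models and the Jones polynomial}, Topology \textbf{26} (1987), 395--407.

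\bibitem[KuWi24]{KuWi24} R.~Kumar R and M.~Wirth, \emph{Operator-valued twisted Araki--Woods algebras}, preprint, 2024.

\bibitem[LiMi95]{LiMi95} A.~Liguori and M.~Mintchev, \emph{Fock representations of quantum fields with generalized statistics}, Comm. Math. Phys. \textbf{169} (1995), 635--652.

\bibitem[MaSr13]{MaSr13} O.~T. Margetts and R.~Srinivasan, \emph{Invariants for $E_0$--semigroups on II$_1$ factors}, Comm. Math. Phys. \textbf{323} (2013), 1155--1184; arXiv:1209.1283.

\bibitem[Pow88]{Pow88} R.~T. Powers, \emph{An index theory for semigroups of $*$--endomorphisms of $\cB(H)$ and type II$_1$ factors}, Canad. J. Math. \textbf{40} (1988), 86--114.

\bibitem[Shl99]{Shl99} D.~Shlyakhtenko, \emph{$A$--valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999), 1--47.

\bibitem[Ske06]{Ske06} M.~Skeide, \emph{The index of (white) noises and their product systems}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{9} (2006), 617--655; arXiv:math/0601228.

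\bibitem[Ske16]{Ske16} M.~Skeide, \emph{Classification of $E_0$--semigroups by product systems}, Mem. Amer. Math. Soc. \textbf{240} (2016), no.~1137; arXiv:0901.1798.

\end{thebibliography}

\end{document}
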